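\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\del\partial
\newcommand\W{\mathcal W}
\newcommand\G{\mathcal G}
\newcommand\D{\mathcal D}
\newcommand\str{\mathcal E}
\newcommand\II{\mathrm{II}}
\newcommand\ulam{\underline\lambda}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\begin{document}

\title{\bf\Large Cosmic no-hair for self-gravitating fluids with bounded variation\\
in Gowdy and surface symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Einstein--Euler equations with a positive cosmological constant and the pressure law $p=K\rho$, $0<K<1$, in Gowdy symmetry on $T^3$ or in surface symmetry. We first reduce these equations to balance laws with algebraic sources. A random choice method then produces a future-global entropy solution from expanding initial data of bounded variation, with no restriction on their size. We prove that this spacetime is future causally geodesically complete and that its metric and second fundamental form approach those of de Sitter space, as seen by any observer. The convergence of the metric holds for every global weak solution. This establishes the cosmic no-hair conjecture in these classes, with shock waves allowed. The fluid itself need not become homogeneous. For $1/3<K<2/3$ we show that the density contrast blows up for an open set of Gowdy data accumulating at the Friedmann data, which confirms a prediction of Rendall for the coupled system.
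\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the late-time behavior of expanding universes filled with a perfect fluid, when the cosmological constant $\Lambda$ is positive. Large data must be expected to produce shock waves, so we work with weak solutions. Our main result is a proof of the cosmic no-hair conjecture for the Einstein--Euler system in Gowdy symmetry and in surface symmetry, for large data and for every sound speed strictly between zero and the light speed. We also prove that the density of the fluid can become arbitrarily inhomogeneous while the geometry settles down.

The conjecture goes back to Gibbons and Hawking \cite{GH}. It asserts that such a universe eventually looks like de Sitter space to each observer. Wald \cite{Wald} treated homogeneous spacetimes. For large inhomogeneous data, it was proved for collisionless matter by Tchapnda and Rendall \cite{TR} and Tchapnda and Noutchegueme \cite{TN} in surface symmetry, and by Andr\'easson and Ringstr\"om \cite{AR} in Gowdy symmetry. Scalar fields are studied in \cite{Rad}, and plane-symmetric stiff fluids, which do not form shocks, in \cite{LT}. For $0<K<1$, the theorems known to us concern smooth perturbations of special solutions; see \cite{RS,Speck,LVK} for $K\le1/3$ and \cite{FMO} for tilted fluids with $K>1/3$. Weak solutions with torus symmetry have been studied in \cite{BLSS,LR,GL} and, at the finite energy level, in the recent papers \cite{LL1,LL2}. To our knowledge, the no-hair question for these fluids had remained open.

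The spacetimes under consideration are diffeomorphic to $[t_0,+\infty)\times S^1\times\Sigma$, where $S^1=\mathbb R/2\pi\mathbb Z$ and $\Sigma$ is a closed surface. In areal coordinates their metric is
\begin{equation}\label{metric}
g=-N^2dt^2+b^2dx^2+e^{2t}h,
\end{equation}
with $N,b>0$ depending on $(t,x)$. In {\bf Gowdy symmetry}, $\Sigma=T^2$ and
\[
h=e^{P}(dy^1+Q\,dy^2)^2+e^{-P}(dy^2)^2,\qquad P=P(t,x),\quad Q=Q(t,x),
\]
and we set $c_\Sigma=0$. In {\bf surface symmetry}, $h$ is a fixed metric of constant curvature $c_\Sigma\in\{-1,0,1\}$, and we set $P=Q=0$ in all equations below. We assume that
\begin{equation}\label{Lam}
\Lambda_*(t):=\Lambda-c_\Sigma e^{-2t}>0\quad\text{for } t\ge t_0,
\end{equation}
which restricts the spherical case only. The field equations are
\begin{equation}\label{EE}
\mathrm{Ric}-\tfrac12\mathrm{Scal}\,g+\Lambda g=T,\qquad \mathrm{div}\,T=0,\qquad
T=(\rho+p)\,u^\flat\otimes u^\flat+p\,g,
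\end{equation}
where $\rho>0$ is the mass-energy density, $u$ is the unit future-directed velocity, and $p=K\rho$ with $K=k^2$, $k\in(0,1)$.

We proceed as follows. In Section~\ref{sec:2}, we multiply the density by $N^2$ and obtain a closed system whose sources contain no derivatives. Weighted fluid variables of this kind appear in \cite{LR,GL}. Section~\ref{sec:3} recalls the Riemann problem.

In Section~\ref{sec:4}, we construct global solutions (Theorem~\ref{th:exist}). The guiding idea is taken from LeFloch and Xiang's study of fluids on a Schwarzschild background \cite{LX}, which builds on Nishida \cite{Nishida} and Smoller and Temple \cite{ST}. When waves are measured by the jump of the logarithm of the density, interactions never increase their total strength, so the variation can grow only through the geometric sources. Fractional-step schemes for self-gravitating fluids were used earlier in \cite{GT,BLSS,GL}. Our new estimate for the fluid is the decay of its largest Riemann invariant, which holds for all $K$ and all velocities. It is combined with bounds for the lapse and the gravitational waves that follow the pattern of \cite{AR}. Section~\ref{sec:5} then establishes the no-hair property (Theorem~\ref{th:nohair}).

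In Section~\ref{sec:6}, we turn to Rendall's prediction \cite{Rendall} that the density contrast blows up when $K>1/3$. For the coupled system it was supported by numerical experiments \cite{BMO}. Oliynyk \cite{Oliynyk} proved it on a fixed background, for a range of $K$ just above $1/3$. We prove it for the Einstein--Euler system and $1/3<K<2/3$, with the exact rate (Theorem~\ref{th:contrast}). Section~\ref{sec:7} lists what is left open.

\section{The Einstein--Euler equations in areal coordinates}
\label{sec:2}

\subsection*{Derivation of the equations}

Let $e_0=N^{-1}\del_t$ and $e_1=b^{-1}\del_x$. By symmetry, $u=\cosh\theta\,e_0+\sinh\theta\,e_1$ for some {\bf rapidity} $\theta$. We introduce
\[
\alpha=\frac{1+K}2,\quad \beta=\frac{1-K}2,\quad \gamma=k+\frac1k>2,\quad
a=\frac Nb,\quad \lambda=\Lambda_*N^2,\quad \mu=e^\sigma=N^2\rho .
\]
The components $T^{00},T^{01},T^{11}$ in this frame, multiplied by $N^2$, are
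\[
E=\mu(\alpha\cosh2\theta+\beta),\qquad J=\alpha\mu\sinh2\theta,\qquad S=\mu(\alpha\cosh2\theta-\beta).
\]
They satisfy
\begin{equation}\label{alg}
E-S=2\beta\mu,\qquad \mu,|J|\le E\le\mu e^{2|\theta|},\qquad KE\le S\le E.
\end{equation}
The gravitational waves are described by the complex variables
\[
Z_\pm=\tfrac12(\del_t\pm a\del_x)P+\tfrac i2e^P(\del_t\pm a\del_x)Q,
\]
with energy $\W=\frac12(|Z_+|^2+|Z_-|^2)$ and flux $\G=\frac12(|Z_-|^2-|Z_+|^2)$.

Write $g=\tilde g+r^2h$ with $r=e^t$, and view $\phi=(P,Q)$ as a map into the hyperbolic plane with metric $g_{\mathbb H}=dP^2+e^{2P}dQ^2$. The restriction of the Einstein tensor to the $(t,x)$-plane is
\[
-\frac2r\nabla^2r+\Big(\frac2r\Box r+\frac{|\nabla r|^2-c_\Sigma}{r^2}+\frac14|d\phi|^2\Big)\tilde g-\frac12\phi^*g_{\mathbb H},
\]
where derivatives refer to $\tilde g$. On the symmetry orbits, its trace part is
$(-\frac12\mathrm{Scal}(\tilde g)+r^{-1}\Box r+\frac14|d\phi|^2)\,r^2h$, and its trace-free part vanishes exactly when $\phi$ solves the wave map equation with weight $r^2$. The Einstein equations are therefore
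\begin{align}
&2\del_t\ln N=3-\lambda+S+\W,\qquad 2\del_t\ln b=\lambda-1+E+\W,\label{Nb}\\
&2a\,\del_x\ln N=-(J+\G),\label{con}\\
&\del_t(Z_\pm/a)\mp\del_xZ_\pm=-a^{-1}\big(Z_++Z_-+2i(\im Z_\mp)Z_\pm\big),\label{wave}\\
&\del_t(a^{-1}\del_t\ln b)-\del_x(a\,\del_x\ln N)=a^{-1}\big(\del_t\ln a-1+\Lambda N^2-K\mu-\re (Z_+\overline{Z_-})\big),\label{last}
\end{align}
while the Euler equations are
\begin{equation}\label{euler}
\begin{aligned}
\del_t(E/a)+\del_xJ&=a^{-1}\big((\del_t\ln N-2)E-S\,\del_t\ln b-2K\mu\big),\\
\del_t(J/a)+\del_xS&=a^{-1}(\del_t\ln a-2)J-(E-S)\,\del_x\ln N .
\end{aligned}
\end{equation}
We collect the unknowns in the vector $Y=(\sigma,\theta,Z_+,Z_-,\ln N,\ln a)$.

\begin{definition}\label{def}
An {\bf initial data set} consists of the values of $\rho,\theta,N,b,P,Q,\del_tP,\del_tQ$ at $t=t_0$, such that $N,P,Q$ are Lipschitz continuous, $Y$ has bounded variation on $S^1$, and \eqref{con} holds. A {\bf global weak solution} is a solution of \eqref{Nb}--\eqref{euler} in the sense of distributions, with $N,P,Q$ locally Lipschitz continuous and
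\begin{equation}\label{reg}
Y\in L^\infty_{\rm loc}\big([t_0,+\infty);BV(S^1)\big)\cap \mathrm{Lip}_{\rm loc}\big([t_0,+\infty);L^1(S^1)\big).
\end{equation}
It is an {\bf entropy solution} if $\mathrm{div}(\rho^{1/(1+K)}u)\ge0$.
\end{definition}

\begin{remark}\label{rem:lip}
The coefficient $b$ may jump in $x$, but this is an effect of the coordinates. The function $\tilde x=\int_0^xb\,dx'$ defines a locally bi-Lipschitz change of variables, after which
$\tilde g=-N^2dt^2+(d\tilde x-B\,dt)^2$ with $B=\int_0^x\del_tb\,dx'$. By \eqref{Nb} and \eqref{reg}, $B$ is locally Lipschitz continuous, and hence so is $g$. Geodesics are understood in these coordinates, in the sense of Filippov.
\end{remark}

\subsection*{The reduced system}

Set $\kappa=\lambda-1-2K/\beta$. Substituting \eqref{Nb} and \eqref{con} into \eqref{euler} gives
\begin{equation}\label{red}
\begin{aligned}
\del_t(E/a)+\del_xJ&=a^{-1}\big(-\lambda E+\beta\mu(\kappa+\W)\big),\\
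\del_t(J/a)+\del_xS&=a^{-1}\big(-\lambda J+\beta\mu\,\G\big).
\end{aligned}
\end{equation}
The {\bf reduced system} consists of \eqref{Nb}, \eqref{wave} and \eqref{red}, regarded as equations for $Y$. In terms of $A=N^{-2}$, the equations \eqref{Nb} take the form
\begin{equation}\label{Aa}
\del_tA=\Lambda_*-(3+S+\W)A,\qquad \del_t\ln a=2-\lambda-\beta\mu .
\end{equation}

\begin{proposition}[From the reduced system to the Einstein equations]\label{prop:red}
A solution of the reduced system which satisfies \eqref{reg} and starts from an initial data set determines a global weak solution.
\end{proposition}

\begin{proof}
1. Taking $x$ as the evolution variable, \eqref{wave} is a continuity equation whose coefficient $1/a$ is locally bounded and locally Lipschitz continuous in $t$. The method of characteristics therefore applies. Along almost every curve $dx/dt=\mp a$, we have
\begin{equation}\label{Zode}
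\frac{dZ_\pm}{dt}=\big(1-\lambda-\beta\mu-2i\im Z_\mp\big)Z_\pm-Z_\mp .
\end{equation}
Multiplying by $\overline{Z_\pm}$, we obtain
\begin{equation}\label{WG}
\begin{aligned}
\del_t(\W/a)+\del_x\G&=-a^{-1}\big((\lambda+\beta\mu)\W+2\re(Z_+\overline{Z_-})\big),\\
\del_t(\G/a)+\del_x\W&=-a^{-1}(\lambda+\beta\mu)\G .
\end{aligned}
\end{equation}

2. Consider the measure $\mathcal C(t)=2\del_x\ln N+(J+\G)/a$ on $S^1$. From \eqref{Nb} and the second equations in \eqref{red} and \eqref{WG},
\[
\del_t\mathcal C=-\del_x\lambda-\lambda(J+\G)/a .
\]
By the chain rule for BV functions, $\del_x\lambda=2\hat\lambda\,\del_x\ln N$, where $\hat\lambda$ is locally bounded and equals $\lambda$ almost everywhere. Thus $\del_t\mathcal C=-\hat\lambda\,\mathcal C$. Since $\mathcal C(t_0)=0$, Gronwall's inequality for the total mass of $|\mathcal C|$ gives $\mathcal C\equiv0$. Hence \eqref{con} holds, $N$ is locally Lipschitz continuous, and \eqref{red} implies \eqref{euler}.

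3. Write $Z_++Z_-=X_1+iX_2$ and $Z_+-Z_-=V_1+iV_2$. Define $P,Q$ from their initial values by $\del_tP=X_1$ and $\del_tQ=e^{-P}X_2$. The difference of the two equations \eqref{wave} is
\[
\del_t(V_1/a)=\del_xX_1,\qquad \del_t(V_2/a)-\del_xX_2=(X_1V_2-X_2V_1)/a .
\]
The first identity gives $\del_xP=V_1/a$. The second then reads $\del_t(e^{-P}V_2/a)=\del_x(e^{-P}X_2)$, and gives $\del_xQ=e^{-P}V_2/a$. So $Z_\pm$ are related to $P,Q$ as required.

4. Twice the left-hand side of \eqref{last} equals $\del_t\big((\lambda-1+E+\W)/a\big)+\del_x(J+\G)$. We evaluate it with the first equations in \eqref{red} and \eqref{WG}, together with
$\del_t\lambda=\lambda(1-\lambda+S+\W)+2\Lambda N^2$. The result is
\[
2a^{-1}\big(1-\lambda-\beta\mu+\Lambda N^2-K\mu-\re(Z_+\overline{Z_-})\big),
\]
which is twice the right-hand side of \eqref{last}.
\end{proof}

\subsection*{The source terms}

If the $x$-derivatives are deleted from the reduced system, we are left with the {\bf source system}. It consists of \eqref{Aa}, \eqref{Zode} and
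\[
\del_t(E\pm J)=(2-2\lambda-\beta\mu)(E\pm J)+\beta\mu(\kappa+|Z_\mp|^2).
\]
Since $E\pm J=\mu(\alpha e^{\pm2\theta}+\beta)$, the last two equations are equivalent to
\begin{equation}\label{ode}
\del_t\sigma=2-2\lambda-\beta\mu+\kappa\,\frac{\beta\cosh2\theta}{D}+R_1,\qquad
\del_t\theta=-\kappa f(\theta)+R_2,
\end{equation}
where $D=\alpha+\beta\cosh2\theta$, $f=\beta\sinh2\theta/(2D)$, and
\[
R_1=\beta\,\frac{e^{-2\theta}|Z_-|^2+e^{2\theta}|Z_+|^2}{2D},\qquad
R_2=\beta\,\frac{(\alpha e^{-2\theta}+\beta)|Z_-|^2-(\alpha e^{2\theta}+\beta)|Z_+|^2}{4\alpha D}.
\]
All the functions of $\theta$ appearing here are bounded on $\mathbb R$, as are their derivatives. For later use, we write
\[
\kappa=\kappa_0+\lambda-3,\qquad \kappa_0=\frac{1-3K}{\beta},\qquad
\psi_\pm(\theta)=\frac\beta D\Big(\cosh2\theta\mp\frac\gamma2\sinh2\theta\Big).
\]
Then the {\bf Riemann invariants} $w_\pm=\sigma\pm\gamma\theta$ have the sources
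\begin{equation}\label{Gpm}
G_\pm=-4+\kappa_0\psi_\pm-(\lambda-3)(2-\psi_\pm)-\beta\mu+R_1\pm\gamma R_2 .
\end{equation}

\section{The Riemann problem}
\label{sec:3}

\subsection*{Wave curves}

We recall from \cite{ST} (see also \cite[Section 6]{LX}) the solution of the Riemann problem for
\begin{equation}\label{flat}
\del_tE+\del_xJ=0,\qquad \del_tJ+\del_xS=0 .
\end{equation}
The characteristic speeds are $v_\pm=\tanh(\theta\pm\operatorname{artanh}k)$, and smooth solutions satisfy $(\del_t+v_\pm\del_x)w_\pm=0$. Across a shock, $\sinh|[\theta]|=\frac2\gamma\sinh\frac{|[\sigma]|}2$, where brackets denote the right value minus the left value. Put
\[
\Phi(s)=\gamma\operatorname{arsinh}\Big(\frac2\gamma\sinh\frac s2\Big),\qquad
\omega(s)=\begin{cases}s,&s\ge0,\\-\Phi(-s),&s<0.\end{cases}
\]
On $[0,+\infty)$, the function $\Phi$ is convex, with $\Phi(0)=0$ and $1\le\Phi'\le\gamma/2$. The jump $j=([\sigma],\gamma[\theta])$ equals $(-s,\omega(s))$ across a $1$-wave and $(s,\omega(s))$ across a $2$-wave. The wave is a rarefaction if $s>0$ and a Lax shock if $s<0$. Every jump can be written in exactly one way as
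\[
j=\big(s_2-s_1,\ \omega(s_1)+\omega(s_2)\big),
\]
and this solves the Riemann problem. All wave speeds lie in $(-1,1)$, and the solution satisfies the entropy inequality
\begin{equation}\label{ent}
\del_t\big(\mu^{1/(1+K)}\cosh\theta\big)+\del_x\big(\mu^{1/(1+K)}\sinh\theta\big)\ge0 .
\end{equation}

\subsection*{Wave strengths}

The {\bf strength} of a jump is $\str(j)=|s_1|+|s_2|$. It is the total variation of $\ln\mu$ in the Riemann solution. The following properties are classical, and we include their short proof.

\begin{proposition}[Wave strength and maximum principle]\label{prop:str}
The strength $\str(j)$ is comparable to $|j|$, with constants depending only on $k$, and
\begin{equation}\label{tri}
\str(j'+j'')\le\str(j')+\str(j'').
\end{equation}
In a Riemann solution, $\sigma+\gamma|\theta|$ does not exceed the larger of its two initial values.
\end{proposition}

\begin{proof}
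We have $|[\sigma]|\le\str$ and $|[\theta]|\le\str/2$. If $s_1s_2\le0$, then $\str=|[\sigma]|$. Otherwise $\str\le\gamma|[\theta]|$. This proves the first claim.

Let $s_1,s_2$ be the parameters of $j'+j''$. If $s_1s_2\le0$, then \eqref{tri} follows from $\str=|[\sigma]|$. If both are positive, it follows from $\str=\gamma[\theta]$ and $\omega(s)\le s^+$. Suppose that both are negative, and set
\[
q_1=(s_1')^-+(s_1'')^-+(s_2')^++(s_2'')^+,\qquad q_2=(s_2')^-+(s_2'')^-+(s_1')^++(s_1'')^+ .
\]
Then $q_1-q_2=[\sigma]=|s_1|-|s_2|$. Since $\Phi$ is superadditive,
\[
\Phi(q_1)+\Phi(q_2)\ge-\gamma[\theta]=\Phi(|s_1|)+\Phi(|s_2|).
\]
As $\Phi$ is increasing, $q_1\ge|s_1|$ and $q_2\ge|s_2|$. Adding these inequalities gives \eqref{tri}.

Finally, $\omega(s)\le s$, so $[w_+]\le0$ across a $1$-wave and $[w_-]\ge0$ across a $2$-wave. In the middle state, $w_+$ is thus at most its left value and $w_-$ is at most its right value. Both invariants are monotone within rarefactions, and $\max(w_+,w_-)=\sigma+\gamma|\theta|$.
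\end{proof}

\section{The initial value problem}
\label{sec:4}

\subsection*{A random choice method}

Divide $S^1$ into cells $I_j=(x_j,x_j+\Delta x)$ and set $t_n=t_0+n\Delta t$. We take $\Delta t=\Delta x/(2\bar a)$, where $\bar a$ is the upper bound for $a$ given by Lemma~\ref{lem:sup} below. Let $\xi_1,\xi_2,\ldots$ be independent and uniformly distributed in $(0,1)$. The approximate solution $Y^\Delta(t,\cdot)$ is constant on each cell. Initially it takes a value of the data in that cell, and it evolves as follows.
\begin{enumerate}
\item For $t_{n-1}<t<t_n$, solve the source system in each cell.
\item At $t=t_n$, freeze $N$ and $a$. Starting from $Y^\Delta(t_n-)$, solve
\begin{equation}\label{hom}
\del_t(E/a)+\del_xJ=0,\qquad\del_t(J/a)+\del_xS=0,\qquad \del_t(Z_\pm/a)\mp\del_xZ_\pm=0
\end{equation}
for a time $\Delta t$, and call the result $\widetilde Y_n$. Then set $Y^\Delta(t_n+)=\widetilde Y_n(x_j+\xi_n\Delta x)$ on $I_j$.
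\end{enumerate}
In the variable $\int dx/a$, the system \eqref{hom} consists of \eqref{flat} and two linear transport equations. It is therefore solved by juxtaposing Riemann solutions, and these do not meet within the time $\Delta t$.

\subsection*{Decay estimates}

In this section and the next, constants depend on the data, $K$ and $\Lambda$. They do not depend on the mesh or on the $\xi_n$.

\begin{lemma}[Uniform decay]\label{lem:sup}
The approximate solutions exist for all $t\ge t_0$ and satisfy
\begin{equation}\label{decay}
|Z_\pm|\le Ce^{-t},\qquad E\le e^{\sigma+\gamma|\theta|}\le Ce^{-3t},\qquad
|A-\Lambda/3|\le Ce^{-2t},\qquad |\ln N|+|\ln a+t|\le C .
\end{equation}
\end{lemma}

\begin{proof}
The sampling step leaves $N$ and $a$ unchanged. It does not increase
\[
z=\max_{x,\pm}|Z_\pm|\quad\text{or}\quad M=\max_x(\sigma+\gamma|\theta|),
\]
the latter by Proposition~\ref{prop:str}. It is thus enough to study the source system.

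\smallskip
\noindent{\bf Step 1. The geometry.} Since $S,\W\ge0$, \eqref{Aa} gives $A\le\bar A(t)$, where
$\bar A'+3\bar A=\Lambda_*$ and $\bar A(t_0)=\sup A(t_0,\cdot)$. We have $\bar A=\Lambda/3+O(e^{-2t})$. By \eqref{Lam}, it follows that
\begin{equation}\label{ulam}
\lambda\ge\ulam(t):=\Lambda_*/\bar A=3+O(e^{-2t}).
\end{equation}
Now \eqref{Aa} gives $\del_t\ln a\le2-\ulam$, and \eqref{Zode} gives $z'\le(2-\ulam)z$. Therefore
\begin{equation}\label{az}
a\le Ce^{-t},\qquad z\le Ce^{-t}.
\end{equation}
In particular, $\bar a$ is determined by the data.

\smallskip
\noindent{\bf Step 2. The fluid.} Suppose that $M$ is attained by $w_+$, so that $\theta\ge0$ at that point. The other case is symmetric. For $\theta\ge0$, we have $D\ge\max(1,\beta\cosh2\theta)$ and
\[
(1-\gamma/2)\cosh2\theta\le\cosh2\theta-\tfrac\gamma2\sinh2\theta\le1 .
\]
Hence $1-\gamma/2\le\psi_+\le\beta$. If $K\le1/3$, then $\kappa_0\psi_+\le1-3K\le1$. If $K>1/3$, then
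\[
\kappa_0\psi_+\le|\kappa_0|\Big(\frac\gamma2-1\Big)=\frac{(3K-1)(1-k)}{k(1+k)}\le2k(1-k)\le1 .
\]
Moreover, $2-\psi_+$ is positive and bounded. From \eqref{Gpm}, \eqref{ulam} and \eqref{az}, we conclude that
\[
M'\le-3+Ce^{-2t}.
\]
Together with \eqref{alg} and $\gamma>2$, this proves the second estimate in \eqref{decay}.

\smallskip
\noindent{\bf Step 3. The remaining bounds.} We now know that $S+\W=O(e^{-2t})$. By \eqref{Aa} and \eqref{Lam}, $A$ is bounded away from zero and $A=\Lambda/3+O(e^{-2t})$. Thus $\lambda=3+O(e^{-2t})$ and $\del_t\ln a=-1+O(e^{-2t})$. The right-hand sides of \eqref{ode} are bounded, so each step of the scheme can be completed.
\end{proof}

\subsection*{Total variation estimate}

Let $\mathcal V(t)$ be the sum of the strengths $\str$ of the fluid jumps at all cell interfaces, plus the total variations of $Z_\pm$, $\ln N$ and $\ln a$. By Proposition~\ref{prop:str}, $\mathcal V$ is comparable to $TV(Y^\Delta)$.

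\begin{lemma}[Growth of the total variation]\label{lem:tv}
One has $\mathcal V(t)\le Ce^{Ct}$. On each bounded time interval, $Y^\Delta$ is uniformly bounded and
$\|Y^\Delta(t)-Y^\Delta(t')\|_{L^1}\le C(|t-t'|+\Delta t)$.
\end{lemma}

\begin{proof}
The waves in $\widetilde Y_n$ have the same total strength as the jumps of $Y^\Delta(t_n-)$. By \eqref{tri}, sampling does not increase this quantity. It does not increase $TV(Z_\pm)$ either.

By Lemma~\ref{lem:sup}, $Y^\Delta$ stays in a convex set of the form
\[
\{\sigma+\gamma|\theta|\le C,\ |Z_\pm|\le C,\ |\ln N|\le C\}.
\]
On this set, the source system written for $Y$ has a bounded and Lipschitz continuous right-hand side. Indeed, $\mu$, $S$ and their derivatives in $(\sigma,\theta)$ are $O(E)$, and the other coefficients have bounded derivatives in $\theta$. No lower bound on the density is needed here. During one time step, the jump $[Y^\Delta]$ at an interface therefore changes by $O(\Delta t)|[Y^\Delta]|$. Using \eqref{tri} again, we obtain
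\[
\mathcal V(t_n+)\le(1+C\Delta t)\,\mathcal V(t_{n-1}+).
\]

Sampling changes $Y^\Delta$ by $O(\Delta x\,\mathcal V)$ in $L^1$, and the source step changes it by $O(\Delta t)$. This gives the continuity in time. In particular, the mean of $Y^\Delta$ is locally bounded in time, and the sup-norm bound follows from the bound on the variation.
\end{proof}

\subsection*{The global existence theory}

\begin{theorem}[Global existence for large data]\label{th:exist}
Let $\Lambda>0$ and $0<K<1$, and assume \eqref{Lam}. Every initial data set in Gowdy or surface symmetry admits a global entropy solution of the Einstein--Euler equations which satisfies \eqref{decay} and $TV(Y(t))\le Ce^{Ct}$.
\end{theorem}

\begin{proof}
We adapt Glimm's argument \cite{Glimm}. Write the reduced system as
$\del_t\mathbf U(Y)+\del_x\mathbf F(Y)=\mathbf S(t,Y)$, where
\[
\mathbf U=(E/a,\,J/a,\,Z_\pm/a,\,\ln N,\,\ln a),\qquad \mathbf F=(J,\,S,\,\mp Z_\pm,\,0,\,0).
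\]
Between the times $t_n$, we have $\del_t\mathbf U(Y^\Delta)=\mathbf S(t,Y^\Delta)$ exactly. For a test function $\varphi$, set
\[
\mathbf e_n=\sum_j\varphi(t_n,x_j)\int_{I_j}\big(\mathbf U(Y^\Delta(t_n+))-\mathbf U(\widetilde Y_n)\big)\,dx .
\]
The function $\widetilde Y_n$ is obtained from an exact solution of \eqref{hom}, which stays within $O(\Delta t)$ of $Y^\Delta(t_n-)$ in $L^1$. Hence
\[
\int\varphi(t_n)\big(\mathbf U(Y^\Delta(t_n+))-\mathbf U(Y^\Delta(t_n-))\big)dx
=\mathbf e_n+\Delta t\int\del_x\varphi(t_n)\,\mathbf F(Y^\Delta(t_n-))\,dx+O(\Delta t^2).
\]
Each $\mathbf e_n$ is $O(\Delta t)$ and has mean zero when $\xi_1,\ldots,\xi_{n-1}$ are given. The variance of $\sum_n\mathbf e_n$ is therefore $O(\Delta t)$. We can thus choose a sequence of meshes and sampling values along which these sums tend to zero for a countable dense family of test functions. By Lemma~\ref{lem:tv} and Helly's theorem, a subsequence of $Y^\Delta(t)$ converges in $L^1$ for every $t$. The limit solves the reduced system, takes the initial data, and inherits all the bounds. By Proposition~\ref{prop:red}, it defines a global weak solution.

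We apply the same argument to the density $a^{-1}\mu^{1/(1+K)}\cosh\theta$ and the flux $\mu^{1/(1+K)}\sinh\theta$, with $\varphi\ge0$. By \eqref{ent}, the balance law satisfied by this pair for smooth solutions holds for the limit as an inequality. We multiply it by the positive Lipschitz function $e^{2t}N^{1-2/(1+K)}$ and use \eqref{Nb} and \eqref{con}. The algebraic terms cancel exactly as they do for smooth solutions, and we find $\mathrm{div}(\rho^{1/(1+K)}u)\ge0$.
\end{proof}

\section{The cosmic no-hair property}
\label{sec:5}

Let $H=\sqrt{\Lambda/3}$. Denote by $\bar g(t)$ and $\II(t)$ the metric and the second fundamental form of the slices of constant $t$, with the sign chosen so that $\II>0$ means expansion. All estimates below are in the essential supremum norm on these slices.

\subsection*{Convergence of the metric}

The first statement uses neither the scheme nor the entropy condition.

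\begin{proposition}[Asymptotics of an arbitrary weak solution]\label{prop:any}
For every global weak solution, there is a metric $g_\infty=b_\infty^2dx^2+h_\infty$ such that
\begin{equation}\label{ginf}
N=H^{-1}+O(e^{-t}),\qquad e^{-2t}\bar g=g_\infty+O(e^{-t}).
\end{equation}
Here $b_\infty$ is bounded above and away from zero, and $h_\infty$ is Lipschitz continuous.
\end{proposition}

\begin{proof}
The bounds \eqref{ulam} and \eqref{az} hold for any weak solution, by integrating \eqref{Aa} at fixed $x$ and \eqref{Zode} along characteristics. By \eqref{red} and \eqref{alg},
\[
\frac d{dt}\int\frac Ea\,dx=\int\frac{-3E+(1-3K)\mu-(\lambda-3)(E-\beta\mu)+\beta\mu\W}{a}\,dx
\le(-2+Ce^{-2t})\int\frac Ea\,dx .
\]
Similarly, \eqref{WG} gives $\frac d{dt}\int\W/a\,dx\le(2-\ulam)\int\W/a\,dx$. Thus
\[
\int E/a\,dx=O(e^{-2t}),\qquad \int\W/a\,dx=O(e^{-t}).
\]
By \eqref{con}, the oscillation of $\ln N$ on $S^1$ is $O(e^{-t})$. By \eqref{az}, we also have $\int(S+\W)\,dx=O(e^{-2t})$. Averaging the first equation in \eqref{Aa} shows that the mean of $A$ is $\Lambda/3+O(e^{-2t})$. This proves the first estimate in \eqref{ginf}, and gives $\lambda=3+O(e^{-t})$.

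Integrating the first equation in \eqref{Nb}, we now find $\int_t^{+\infty}S\,dt'=O(e^{-t})$, uniformly in $x$. The same bound holds for $E\le S/K$. The second equation in \eqref{Nb} then yields $b=e^tb_\infty(x)(1+O(e^{-t}))$, with $\ln b_\infty$ bounded. In particular, $a\ge e^{-t}/C$. By \eqref{az}, we have $|\del_t\phi|=O(e^{-t})$ and $|\del_x\phi|=O(1)$ in the hyperbolic plane. Hence $h=h_\infty+O(e^{-t})$, with $h_\infty$ Lipschitz continuous.
\end{proof}

\subsection*{Main conclusion}

\begin{theorem}[Cosmic no-hair for the Einstein--Euler system]\label{th:nohair}
Let $\Lambda>0$ and $0<K<1$, and assume \eqref{Lam}. Consider a global weak solution in Gowdy or surface symmetry.
\begin{enumerate}
\item {\bf Convergence to de Sitter space.} Set $\tau=t/H$. For every future inextendible causal curve, there are spatial coordinates $\mathbf x\in\mathbb R^3$ and a constant $C$ such that, for large $\tau$, the causal past of the curve lies in $\{|\mathbf x|\le Ce^{-H\tau}\}$. In this region,
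\[
g=g_{\rm dS}+O(e^{-H\tau}),\qquad g_{\rm dS}=-d\tau^2+e^{2H\tau}|d\mathbf x|^2,
\]
where the error is measured in the standard orthonormal frame of $g_{\rm dS}$.
\item {\bf Isotropization and completeness.} Suppose that the solution satisfies \eqref{decay}, as does the solution of Theorem~\ref{th:exist}. Then, in an orthonormal frame adapted to the slices,
\[
\II=H\bar g+O(e^{-t}),\qquad T=O(e^{-3t}),\qquad \mathrm{Ric}=\Lambda g+O(e^{-3t}),
\]
and the spacetime is future causally geodesically complete.
\end{enumerate}
\end{theorem}

\begin{proof}
1. By \eqref{ginf}, the spatial projection of a causal curve parametrized by $t$ has speed $O(e^{-t})$ with respect to $g_\infty$. Since the slices are compact, $t\to+\infty$ along an inextendible curve, and its projection converges to a point $q\in S^1\times\Sigma$. At time $t$, its causal past lies within a distance $Ce^{-t}$ of $q$. Near $q$, we use the coordinate $\int b_\infty\,dx$ together with coordinates on $\Sigma$ that are orthonormal for $h_\infty$ at $q$, all centered at $q$. Then $g_\infty=|d\mathbf x|^2+O(|\mathbf x|)$, and \eqref{ginf} gives the claim.

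2. From \eqref{decay}, \eqref{Nb} and \eqref{con}, the three quantities
\[
\del_t\ln N,\qquad a\,\del_x\ln N,\qquad \del_t\ln b-1
\]
are $O(e^{-2t})$, while $\del_th=O(e^{-t})$. Since $\II=(2N)^{-1}\del_t\bar g$, the estimate for $\II$ follows. The estimates for $T$ and $\mathrm{Ric}$ follow from \eqref{alg}, \eqref{decay} and \eqref{EE}.

For a vector $X=X^0e_0+\bar X$, with $\bar X$ tangent to the slice, the Hessian of $t$ is
\[
\nabla^2t(X,X)=-N^{-2}\big((\del_t\ln N)(X^0)^2+2(a\,\del_x\ln N)X^0\bar X^1\big)-N^{-1}\II(\bar X,\bar X).
\]
For large $t$, we have $\II\ge H\bar g/2$. Hence $\nabla^2t(X,X)\le Ce^{-2t}\,dt(X)^2$ for all $X$, almost everywhere. The right-hand side is continuous, so every Filippov geodesic satisfies $\ddot t\le Ce^{-2t}\dot t^2$ for large $t$. Along a future-directed causal geodesic, $\dot t$ is therefore bounded. Since $t\to+\infty$ if the geodesic is inextendible, its affine parameter is unbounded.
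\end{proof}

These conclusions are the order-zero version of the property called ``future asymptotically de Sitter like'' in \cite{AR}. We restrict attention to this order because $\II$ is discontinuous at shocks.

\section{Blow-up of the density contrast}
\label{sec:6}

We now consider smooth data in Gowdy symmetry, with $t_0=0$ and $1/3<K<2/3$, so that $\kappa_0<0$. Let $\D=a\del_x$, which measures gradients on the scale of the horizon. We associate two numbers with the data:
\begin{align*}
\delta&=\sup_{t=0}\big(|\lambda-3|+e^{\sigma+\gamma|\theta|}+|Z_+|+|Z_-|\big),\\
\eta&=\sup_{t=0}\Big(|\D\sigma|+|\D\theta|+|\D\lambda|+\sum_\pm(|\D Z_\pm|+|Z_\pm|)\Big).
\end{align*}
In this section, constants depend only on $K$.

\subsection*{Decay of gradients}

\begin{lemma}[Global regularity]\label{lem:grad}
Let $\nu=(2-3K)/4$. There is $\delta_0>0$ such that, if $\delta+\eta\le\delta_0$, the data generate a global smooth solution. It satisfies \eqref{decay}, with constants depending also on the data, and
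\begin{equation}\label{small}
|\lambda-3|+E\le C\delta e^{-2t},\qquad |Z_\pm|\le C\min(\delta,\eta)e^{-t},\qquad |\D w_\pm|\le C\eta e^{-\nu t}.
\end{equation}
\end{lemma}

\begin{proof}
For smooth solutions, the reduced system is the diagonal hyperbolic system formed by \eqref{Aa}, \eqref{Zode} and
$(\del_t+v_\pm\D)w_\pm=G_\pm$. It has a local smooth solution, which can be continued as long as its $C^1$ norm stays finite \cite{Dafermos}. The proof of Lemma~\ref{lem:sup} applies along characteristics. It gives \eqref{decay} and the first two estimates in \eqref{small}. In particular, $\del_t\ln a=-1+O(\delta)$, and $G_\pm$ are bounded.

Set $\pi_\pm=\D w_\pm$, $\zeta_\pm=\D Z_\pm$ and $\chi=\D\lambda$, and write $|\pi|=\max_\pm|\pi_\pm|$ and $|\zeta|=\max_\pm|\zeta_\pm|$. For any function $v$, we have the commutation formula
\[
(\del_t+v\D)\D=\D(\del_t+v\D)+(\del_t\ln a-\D v)\,\D .
\]
Applying it to the equations, we obtain
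\begin{align*}
(\del_t+v_\pm\D)\pi_\pm&=-\pi_\pm+\kappa_0\psi_\pm'(\theta)\frac{\pi_+-\pi_-}{2\gamma}
+O\big(|\chi|+|\pi|^2+\delta(|\pi|+|\zeta|)\big),\\
(\del_t\mp\D)\zeta_\pm&=-3\zeta_\pm-\zeta_\mp+O\big(\delta(|\pi|+|\zeta|+|\chi|)\big),\\
\del_t\chi&=-4\chi+O\big(\delta(|\pi|+|\zeta|+|\chi|)\big).
\end{align*}
The coupling term in the first equation is bounded by $\ell(\theta)|\pi|$, where
$\ell=|\kappa_0|\gamma^{-1}\max_\pm|\psi_\pm'|$. This function is continuous, tends to zero at infinity, and satisfies $\ell(0)=3K-1$.

To compensate for the larger values of $\ell$, we use the weight $m(\theta)=\exp(-L\tanh^2\theta)$. The function
\[
F(\theta)=2|\kappa_0|f(\theta)\tanh\theta/\cosh^2\theta
\]
is positive for $\theta\ne0$. We may thus fix $L$ so large that $\ell-LF\le3K-1+\nu$ on $\mathbb R$. By \eqref{ode},
\[
(\del_t+v_\pm\D)\ln m(\theta)=-LF(\theta)+O(\delta+|\pi|).
\]
For a constant $L'\ge1$, define
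\[
\Gamma(t)=\sup_x\max\big(m(\theta)|\pi|,\ |\zeta|,\ L'|\chi|\big).
\]
At a point where $\Gamma=m|\pi_\pm|$, the derivative of this quantity along its characteristic is at most
\[
\big(-1+(3K-1+\nu)+C/L'+C\delta+C\Gamma\big)\Gamma=\big(-3\nu+C/L'+C\delta+C\Gamma\big)\Gamma .
\]
At a point where $\Gamma=|\zeta_\pm|$ or $\Gamma=L'|\chi|$, the corresponding derivative is at most $(-2+CL'\delta)\Gamma$. We choose $L'$ with $C/L'\le\nu$, and then $\delta_0$ small. A continuity argument gives $\Gamma'\le-\nu\Gamma$, and hence the last estimate in \eqref{small}. Finally, $\del_t\del_x\ln a=-\del_x(\lambda+\beta\mu)$ is bounded on bounded time intervals. The $C^1$ norm therefore remains finite.
\end{proof}

\subsection*{Growth of the density contrast}

\begin{theorem}[Rendall's instability for the coupled system]\label{th:contrast}
Let $1/3<K<2/3$. There are constants $\delta_0,C_0>0$ with the following property. If smooth Gowdy data satisfy
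\begin{equation}\label{cone}
\delta+\eta<\delta_0,\qquad \max_x\theta(0,x)>C_0\eta,\qquad \min_x\theta(0,x)<-C_0\eta,
\end{equation}
then the solution is global and smooth, the conclusions of Theorem~\ref{th:nohair} hold, and
\begin{equation}\label{rate}
\lim_{t\to+\infty}\frac1t\ln\frac{\max_x\rho(t,x)}{\min_x\rho(t,x)}=\frac{(1+K)(3K-1)}{1-K}>0 .
\end{equation}
In particular, $\sup_x|\del_x\rho/\rho|\to+\infty$. The conditions \eqref{cone} are open in the $C^1$ topology of $Y$. They are satisfied by arbitrarily small smooth perturbations of every sufficiently late slice of a flat, expanding Friedmann solution.
\end{theorem}

\begin{proof}
\noindent{\bf Step 1. The density in terms of the rapidity.} By Lemma~\ref{lem:grad}, the equations \eqref{ode} hold at each fixed $x$ up to errors $O(\eta e^{-\nu t})$. Consider
\[
I=\sigma+(1+K)\ln\cosh\theta+3(1+K)t .
\]
We have $\beta\cosh2\theta/D-(1+K)f\tanh\theta=\beta$ and $\kappa_0\beta=1-3K$. The leading terms in $\del_tI$ thus add up to $-4+(1-3K)+3(1+K)=0$, and $\del_tI=O(e^{-\nu t})$. Since $\ln N$ is bounded, it follows that
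\begin{equation}\label{rho}
\ln\rho=-3(1+K)t-(1+K)|\theta|+O(1),
\end{equation}
uniformly in $(t,x)$, where the bound may depend on the data.

\smallskip
\noindent{\bf Step 2. The rapidity.} If $\delta_0$ is small, then $\kappa\le\kappa_0/2<0$, and
\[
\del_t\theta=|\kappa|f(\theta)+O(\eta e^{-\nu t}),\qquad \kappa\to\kappa_0 .
\]
The function $f$ is odd and increasing, with limit $1/2$ at $+\infty$. Choose $C_0$ so that the time integral of the absolute value of the error term is at most $C_0\eta/2$. At a point $x_+$ where $\theta(0,x_+)>C_0\eta$, we then have $\theta(t,x_+)\ge\theta(0,x_+)/2$ for all $t$. Consequently $\theta(t,x_+)\to+\infty$, and $\theta(t,x_+)/t\to|\kappa_0|/2$. In the same way, $\theta$ stays negative at some point $x_-$. Hence $\theta(t,\cdot)$ has a zero at every time. Also, $|\theta|\le|\kappa_0|t/2+O(1)$ everywhere. Since $|\kappa_0|/2=(3K-1)/(1-K)$, the limit \eqref{rate} follows from \eqref{rho}.

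\smallskip
\noindent{\bf Step 3. Data near a Friedmann solution.} A flat Friedmann solution has $\theta=Z_\pm=0$ and $\lambda+\mu=3$, while $\mu$ and $a$ depend only on $t$ and tend to zero. Take a late slice as the initial one. Keep $\mu$, $a$, $P$, $Q$ and $Z_\pm$ unchanged, set $\theta=\varepsilon\sin x$, and determine $N$ from \eqref{con}, keeping its value at $x=0$. The function $N$ is periodic, because $J$ has mean zero. For small $\varepsilon>0$, we have $\delta\le C\mu$ and $\eta\le C(a+\mu)\varepsilon$. If $a+\mu$ is small enough, then \eqref{cone} holds for all sufficiently small $\varepsilon$.
\end{proof}

\section{Remarks on the scope of the results}
\label{sec:7}

We have not proved that entropy solutions are unique. This is why the first part of Theorem~\ref{th:nohair} is stated for all global weak solutions. Its second part applies to the solutions constructed in Sections~\ref{sec:4} and \ref{sec:6}.

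In spherical symmetry, \eqref{Lam} requires the initial area radius to exceed $\Lambda^{-1/2}$, as in \cite{TN}. This is the radius of the Nariai solution, which is not asymptotically de Sitter. General $T^2$ symmetry is not covered, since the twist constants add a positive term to the equation for $A$ in \eqref{Aa} and spoil the proof of \eqref{ulam}.

Finally, the restriction $K<2/3$ concerns only Section~\ref{sec:6}. It says that the growth rate $3K-1$ of a small rapidity is less than the rate $1$ at which the horizon shrinks. For $K\ge2/3$, Theorems~\ref{th:exist} and \ref{th:nohair} still apply, but we do not determine the behavior of the density contrast.

\end{document}
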